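\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\V}{\mathcal V}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}
\title[Purely infinite $*$-regular rings]{Purely infinite $*$-regular rings and their monoids of projective modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 16E50, 16W10; Secondary 06C15, 16S85, 19A49}
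\keywords{$*$-regular ring, direct finiteness, universal localization, refinement monoid.}

\begin{abstract}
Given a purely infinite simple von Neumann regular algebra over an arbitrary field, we embed it in a $*$-regular algebra with the same monoid of finitely generated projective modules. The larger algebra is obtained by adjoining auxiliary variables and inverting a suitable family of linear expressions in them. It follows that $*$-regular rings need not be directly finite, which answers a question of Handelman in the negative. We also show that every algebra over a field embeds in a purely infinite simple $*$-regular algebra, whose involution can be taken positive definite if the field is formally real, and that every countable abelian group is the $K_0$-group of such an algebra.
\end{abstract}
\maketitle

\section*{Introduction.}

A von Neumann regular ring is \emph{$*$-regular} if it carries an involution for which $x^*x=0$ forces $x=0$. These rings go back to von Neumann's work on operator algebras and continuous geometries, and their familiar examples are all finite in a strong sense. Handelman asked whether this is a general phenomenon \cite[Open Problem 48]{Goodearl}:
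\begin{quote}
\emph{Is every $*$-regular ring directly finite? Is it even unit-regular?}
\end{quote}
There is substantial evidence for a positive answer. Kaplansky proved it when the lattice of projections is complete \cite{Kap}. Ara and Menal showed that, in any $*$-regular ring, $x^*x=1$ implies $xx^*=1$ \cite{AM}. The question also arises for the $*$-regular closures used in connection with the Atiyah problem \cite{AG}, and Herrmann has studied it for rings acting on inner product spaces \cite{Her}. To our knowledge, it has remained open.

In this paper we answer both parts in the negative, over every field. In fact, the existence of a proper involution places no restriction at all on the subalgebras of a regular algebra.

Our work is motivated by the realization problem, which asks which monoids occur as the monoid $\V(R)$ of finitely generated projective modules over a regular ring $R$. Ara, Bosa, Pardo and Sims \cite{ABPS} attach an algebra to each adaptable separated graph, and Ara, Bosa and Pardo \cite{ABP} localize these algebras to realize all finitely generated conical refinement monoids; see \cite{ABCPV} for recent work in this direction. Such algebras are natural candidates for a counterexample, since they have an involution and contain infinite idempotents. The difficulty is that their infinite idempotents come from proper isometries. By the theorem of Ara and Menal, they therefore admit no involution-preserving embedding in a $*$-regular ring.

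We get around this with a construction that has a parallel in \cite{ABPS}. There, the relations of a separated graph lack a desired property, namely commutation of range projections, and imposing it directly would change the monoid. The remedy is to adjoin auxiliary variables, which absorb the discrepancy and are invisible in the monoid. Here the desired property is properness of the involution. Starting with an algebra $L$, we take a separate copy $L^*$ of its opposite algebra and join the two by an auxiliary variable $h=h^*$. This variable serves as the Gram matrix of a generic form, so that no prescribed element of $L$ is required to be an isometry. Further variables $t_i$ supply complements to images, and their sources and targets are chosen so that, as in \cite{ABPS}, the monoid does not change. We then invert a family of expressions that are linear in the variables.

Two things have to be arranged. The family must be closed under adjoints while being large enough to produce a regular ring. It must also avoid creating isotropic vectors for $h$. The second requirement is the delicate one, and it is met by condition (A2) of Definition~\ref{def:admissible}. Our main result is Theorem~\ref{thm:main}: every purely infinite simple regular $K$-algebra $L$ embeds in a $*$-regular $K$-algebra $R$ such that $\V(L)\to\V(R)$ is an isomorphism, and every anisotropic diagonal form over $K$ stays anisotropic over $R$.

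Several of our tools have well-known antecedents. Localizing at a family of objects with no nonzero non-invertible morphisms between them follows Schofield \cite{Sch85,Sch07}; see also Ringel \cite{Ringel}. Adjoining generic isomorphisms of projective modules is due to Bergman \cite{Bergman}, and Lemmas~\ref{lem:linear} and~\ref{lem:schur} are forms of Cohn's linearization \cite{Cohn}. Lemma~\ref{lem:cascade} is an algebraic analogue of the factorization of operator colligations \cite{Brodskii}. We prove all of these in the form in which we use them.

\medskip

The paper is organized as follows. Section~\ref{sec:prelim} fixes terminology. In Section~\ref{sec:pencils} we introduce pencils, which are the linear expressions mentioned above, and admissible families of pencils. In Section~\ref{sec:variables} we adjoin auxiliary variables to obtain a saturated admissible family. The associated algebra $R$ is built in Section~\ref{sec:algebra}, and in Section~\ref{sec:monoid} we show that it is regular and compute its monoid. Finally, in Section~\ref{sec:involution} we prove that its involution is proper and draw the consequences.

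\section{Preliminaries.}\label{sec:prelim}

Throughout, $K$ is a field and $\otimes$ means $\otimes_K$. Algebras are nonzero and unital, and embeddings preserve the unit.

\subsection{Regular rings and involutions.}
A ring $R$ is \emph{regular} if $x\in xRx$ for all $x\in R$. In that case every rectangular matrix $x$ over $R$ satisfies $x=xyx$ for some matrix $y$. Moreover, finitely generated submodules of finitely generated projective modules are direct summands, and every finitely generated projective module is a finite direct sum of principal right ideals \cite[Chapters 1 and 2]{Goodearl}. A ring is \emph{directly finite} if $xy=1$ implies $yx=1$. Unit-regular rings are directly finite \cite[Proposition 5.2]{Goodearl}.

An involution is \emph{proper} if $x^*x=0$ implies $x=0$. It is \emph{positive definite} if $\sum_i x_i^*x_i=0$ implies that all $x_i$ vanish. A tuple $(a_1,\dots,a_d)$ in $K$ is \emph{anisotropic} if $\sum_i a_ic_i^2=0$ has only the zero solution in $K^d$.

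\subsection{Purely infinite simple rings.}
A simple ring $L$ is \emph{purely infinite} if every nonzero right ideal contains an infinite idempotent. By \cite[Section 2]{AGP}, a simple ring is purely infinite exactly when $\V(L)\setminus\{0\}$ is a group, and this group is then mapped isomorphically onto $K_0(L)$.

\emph{From now on $L$ is a fixed purely infinite simple regular $K$-algebra. The letters $P$, $N$, $Q$, with or without decorations, denote finitely generated projective right $L$-modules.} Kernels, images and cokernels of maps between such modules are again finitely generated projective. We shall also use the following facts.
\begin{enumerate}[\rm (P1)]
\item If $P\ne0$, then for every $N$ there is $Q\neq 0$ with $P\cong N\oplus Q$. In particular, every $N$ is isomorphic to $qL$ for an idempotent $q\in L$.
\item If $P,N\neq0$ and $[P]=[N]$ in $K_0(L)$, then $P\cong N$.
\end{enumerate}

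\section{The category of pencils}\label{sec:pencils}

In this section we set up the expressions that will be inverted, and single out the conditions that they must satisfy.

\subsection{Definition of pencils}
Informally, a pencil is an expression $\sum_k a_ku_kb_k^*$, with $a_k,b_k\in L$, that is linear in the variables $u_k$. It is convenient to record it as a tensor.

For a set $\Lambda$, let $U=U_\Lambda$ be the vector space with basis $\{h\}\sqcup\{t_i,t_i^*:i\in\Lambda\}$. We give it the linear involution that fixes $h$ and exchanges $t_i$ with $t_i^*$. For $\sigma\in P\otimes U\otimes N$, define $\sigma^\top\in N\otimes U\otimes P$ by $(p\otimes u\otimes n)^\top=n\otimes u^*\otimes p$. For linear maps $f$ on $P$ and $g$ on $N$, put
$$f\sigma=(f\otimes1\otimes1)(\sigma),\qquad \sigma g^\top=(1\otimes1\otimes g)(\sigma).$$
The \emph{supports} $\lambda(\sigma)\subseteq P$ and $\rho(\sigma)\subseteq N$ are the smallest $K$-subspaces with $\sigma\in\lambda(\sigma)\otimes U\otimes\rho(\sigma)$. They are finite-dimensional, and
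\begin{equation}\label{eq:supports}
\lambda(f\sigma)=f\lambda(\sigma),\qquad \rho(f\sigma)\subseteq\rho(\sigma),\qquad \lambda(\sigma^\top)=\rho(\sigma).
\end{equation}
The \emph{size} of $\sigma$ is $|\sigma|=\dim\lambda(\sigma)+\dim\rho(\sigma)$.

\begin{definition}
A \emph{pencil} over $\Lambda$ is a triple $X=(P,N,\sigma)$ with $\sigma\in P\otimes U\otimes N$. Its \emph{transpose} is $X^\top=(N,P,\sigma^\top)$.

A \emph{morphism} from $X$ to $X'=(P',N',\sigma')$ is a pair $(f,g)$ of $L$-linear maps $f\colon P\to P'$ and $g\colon N'\to N$ such that
$$f\sigma=\sigma'g^\top.$$
Composition is given by $(f',g')\circ(f,g)=(f'f,gg')$.

We call $X$ \emph{left reduced} if $P=\lambda(\sigma)L$, and \emph{right reduced} if $N=\rho(\sigma)L$. It is \emph{reduced} if both hold and $\sigma\ne0$. It is \emph{square} if it is reduced, $P=N$ and $\lambda(\sigma)=\rho(\sigma)$.
\end{definition}

If $(f,g)\colon X\to X'$ is a morphism, then so is $(g,f)\colon X'^\top\to X^\top$. A morphism is an isomorphism exactly when $f$ and $g$ are bijective. A pencil over $\Lambda$ is also a pencil over any larger set, and this does not affect its morphisms.

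\begin{lemma}\label{lem:image}
Let $(f,g)\colon X\to X'$ be a nonzero morphism, with $X$ left reduced and $X'$ right reduced. Put $\tau=f\sigma=\sigma'g^\top$, and call $I=(fP,gN',\tau)$ the \emph{image} of $(f,g)$.
\begin{enumerate}[\rm (1)]
\item We have $0\neq\lambda(\tau)=f\lambda(\sigma)\subseteq\lambda(\sigma')$ and $0\ne\rho(\tau)=g\rho(\sigma')\subseteq\rho(\sigma)$. In particular $f\neq0$, $g\neq0$, the pencil $I$ is reduced, and $|\tau|\le\min\{|\sigma|,|\sigma'|\}$.
\item A nonzero morphism $I\to Y$ yields a nonzero morphism $X\to Y$, and a nonzero morphism $Y\to I$ yields a nonzero morphism $Y\to X'$.
\item If $|\tau|=|\sigma|=|\sigma'|$, then $\lambda(\tau)=\lambda(\sigma')$ and $\rho(\tau)=\rho(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equalities and inclusions in (1) follow from \eqref{eq:supports}. If $\tau$ were zero, then $f$ and $g$ would vanish on generating subspaces, and so would be zero. This proves (1), and (3) follows by counting dimensions.

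For (2), compose with $(f,\mathrm{incl})\colon X\to I$ or with $(\mathrm{incl},g)\colon I\to X'$. The composites are nonzero because $f\colon P\to fP$ and $g\colon N'\to gN'$ are onto.
\end{proof}

\begin{lemma}\label{lem:CH}
Let $W\subseteq N$ be a finite-dimensional subspace with $WL=N$. If $f\in\End_L(N)$ satisfies $fW=W$, then $f$ is an automorphism.
\end{lemma}

\begin{proof}
The characteristic polynomial $\chi$ of $f|_W$ has nonzero constant term. The $L$-linear map $\chi(f)$ vanishes on $W$, and hence on $N$.
\end{proof}

\subsection{Semidefinite tensors}
The next notion imitates a matrix that is the sum of a skew-symmetric matrix and a positive semidefinite one. The kernel of such a matrix lies in the kernel of its symmetric part. We shall eventually prove the same thing for our pencils.

\begin{definition}\label{def:semidefinite}
A tensor $\theta\in N\otimes U\otimes N$ is \emph{semidefinite} if
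$$\theta=\eta-\eta^\top+\sum_{i=1}^d a_i\,n_i\otimes h\otimes n_i$$
for some $\eta\in N\otimes U\otimes N$, some $n_i\in N$ and some anisotropic tuple $(a_1,\dots,a_d)$. We then put $D(\theta)=\operatorname{span}_K\{n_1,\dots,n_d\}$.

A \emph{marking} of a pencil $(P,N,\sigma)$ is an $L$-linear map $\beta\colon P\to N$ such that $\beta\sigma$ is semidefinite and $D(\beta\sigma)\neq0$.
\end{definition}

\begin{lemma}\label{lem:semidefinite}
Let $\theta$ be semidefinite. Then $D=D(\theta)$ depends only on $\theta$, and:
\begin{enumerate}[\rm (1)]
\item $\theta+\theta^\top\in D\otimes h\otimes D$;
\item $D\subseteq\lambda(\theta)=\rho(\theta)$;
\item for every linear map $g\colon N\to N'$, the tensor $g\theta g^\top$ is semidefinite, with $D(g\theta g^\top)=gD$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon\colon U\to K$ be the coefficient of $h$. For every $K$-linear functional $\xi$ on $N$ we have
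$$(\xi\otimes\varepsilon\otimes\xi)(\theta)=\sum_i a_i\xi(n_i)^2,$$
and this vanishes exactly when $\xi(D)=0$. Hence $\theta$ determines $D$. The left side vanishes if $\xi$ kills either support of $\theta$, so $D$ lies in both supports.

Statements (1) and (3) are immediate from the definition. By (1) we have $\lambda(\theta)=\rho(\theta^\top)\subseteq\rho(\theta)+D=\rho(\theta)$, and the reverse inclusion is symmetric.
\end{proof}

Enlarging $\Lambda$ does not affect whether a given tensor is semidefinite, since the new variables can be set equal to zero in $\eta$. Likewise, by (2) and (3), we may replace $N$ by any direct summand containing $\lambda(\theta)$.

\subsection{Admissible families}
Let $H=(L,L,1\otimes h\otimes1)$.

\begin{definition}\label{def:admissible}
An \emph{admissible family} over $\Lambda$ is a class $\Ss$ of reduced pencils over $\Lambda$ that contains $H$, is closed under isomorphism and transposition, and satisfies the following conditions.
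\begin{enumerate}[\rm (A1)]
\item Every nonzero morphism between members of $\Ss$ is an isomorphism.
\item Every marking of a member of $\Ss$ is an isomorphism of $L$-modules.
\item $P\cong N$ for every $(P,N,\sigma)\in\Ss$.
\end{enumerate}
A reduced pencil is \emph{orthogonal} to $\Ss$ if it has no nonzero morphism to or from a member of $\Ss$.
\end{definition}

\begin{example}\label{ex:H}
The pencils isomorphic to $H$ form an admissible family. Indeed, an endomorphism $(f,g)$ of $H$ satisfies $f(1)\otimes1=1\otimes g(1)$, so it is a scalar. A marking $\beta$ of $H$ satisfies $K\beta(1)=K1$ by Lemma~\ref{lem:semidefinite}(2), so it is a nonzero scalar.
\end{example}

The following lemma is the point at which (A2) is used.

\begin{lemma}\label{lem:cascade}
Let $\Ss$ be admissible and let $Y=(N,N,\theta)$ with $\theta$ semidefinite. Suppose that there is a nonzero morphism from a member of $\Ss$ to $Y$. Then at least one of the following holds.
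\begin{enumerate}[\rm (a)]
\item There is a nonzero morphism from $Y$ to a member of $\Ss$.
\item There are decompositions $N=N_1\oplus N_2$, with projections $\pi_1,\pi_2$, and $\theta=\theta_1+\theta_{12}+\theta_2$ such that
\begin{itemize}
\item $(N_1,N_1,\theta_1)\in\Ss$;
\item $\theta_2=\pi_2\theta\in N_2\otimes U\otimes N_2$ is semidefinite, $|\theta_2|<|\theta|$, and $D(\theta_2)=\pi_2D(\theta)\neq0$;
\item $\theta_{12}\in N_1\otimes h\otimes D(\theta_2)$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(f,g)\colon S\to Y$ be nonzero, where $S=(P_S,N_S,\sigma)\in\Ss$. Thus $f\sigma=\theta g^\top$. Put $D=D(\theta)$.

Suppose first that $gD=0$. By Lemma~\ref{lem:semidefinite}(1) we have $\theta^\top g^\top=-\theta g^\top=-f\sigma$. Transposing gives $g\theta=\sigma^\top(-f)^\top$. So $(g,-f)\colon Y\to S^\top$ is a nonzero morphism, and (a) holds.

Suppose now that $gD\ne0$. Since $gf\sigma=g\theta g^\top$, the map $gf$ is a marking of $S$, and hence an isomorphism by (A2). So $N=N_1\oplus N_2$, where $N_1=fP_S$ and $N_2=\ker g$. Put
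$$\theta_1=\pi_1\theta\pi_1^\top,\qquad\theta_{12}=\pi_1\theta\pi_2^\top,\qquad\theta_2=\pi_2\theta\pi_2^\top.$$
We have $\pi_2\theta g^\top=\pi_2f\sigma=0$, and $g$ is injective on $N_1$. Therefore $\pi_2\theta\pi_1^\top=0$. It follows that $\theta=\theta_1+\theta_{12}+\theta_2$, that $\theta_2=\pi_2\theta$, and that $(f,g|_{N_1})$ is an isomorphism from $S$ to $(N_1,N_1,\theta_1)$. It also follows that
$$\theta_{12}=\pi_1(\theta+\theta^\top)\pi_2^\top\in N_1\otimes h\otimes\pi_2D.$$
By Lemma~\ref{lem:semidefinite}(3), $\theta_2$ is semidefinite and $D(\theta_2)=\pi_2D$. The nonzero subspace $f\lambda(\sigma)$ of $\lambda(\theta)$ is killed by $\pi_2$, so $|\theta_2|<|\theta|$.

If $\pi_2D\neq0$, then (b) holds. Otherwise $\theta_{12}=0$, so $S$ is a direct summand of $Y$ and (a) holds.
\end{proof}

\begin{lemma}\label{lem:marking}
Let $\Ss$ be admissible, and let $X=(P,N,\sigma)$ be a left reduced pencil with no nonzero morphism to a member of $\Ss$. Suppose that $X$ has a marking, and choose a marking $\beta$ with $|\beta\sigma|$ minimal. Then $Y=(\beta P,\beta P,\beta\sigma)$ is a square pencil orthogonal to $\Ss$.
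\end{lemma}

\begin{proof}
By Lemma~\ref{lem:semidefinite}(2), both supports of $\beta\sigma$ equal $\beta\lambda(\sigma)$, which is nonzero and generates $\beta P$. So $Y$ is square. Composing with $(\beta,\mathrm{incl})\colon X\to Y$ shows that $Y$ has no nonzero morphism to a member of $\Ss$.

If $Y$ received a nonzero morphism from a member of $\Ss$, then Lemma~\ref{lem:cascade}(b) would hold for $\theta=\beta\sigma$. Then $\pi_2\beta$ would be a marking of $X$ with $|\pi_2\beta\sigma|<|\beta\sigma|$, a contradiction.
\end{proof}

\section{Adjoining auxiliary variables}\label{sec:variables}

In this section we enlarge the family of Example~\ref{ex:H} until it controls every pencil. Roughly speaking, a pencil that is going to be injective should be part of a member of the family, and a new variable provides the missing part.

\begin{definition}
Let $\Ss$ be an admissible family over $\Lambda$. A pencil $J=(P,N,\sigma)$ is \emph{torsion-free} if it is right reduced, $P\ne0$, and there is no nonzero morphism from a member of $\Ss$ to $J$. A \emph{completion} of $J$ is a member of $\Ss$ of the form
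$$J^+=(P,\,N\oplus Q,\,\sigma+\sigma'),\qquad\text{with } Q\neq0\text{ and }\sigma'\in P\otimes U\otimes Q.$$
We say that $\Ss$ is \emph{saturated} if every torsion-free pencil over $\Lambda$ has a completion.
\end{definition}

\begin{remark}\label{rem:orthogonal}
If $J^+$ is a completion of $J$, then $(1_P,\mathrm{pr}_N)\colon J\to J^+$ is a nonzero morphism. So a pencil orthogonal to $\Ss$ is torsion-free and has no completion. In particular, no pencil over $\Lambda$ is orthogonal to a saturated family.
\end{remark}

\begin{lemma}\label{lem:adjoin}
Let $\Ss$ be admissible over $\Lambda$, and let $J=(P,N,\sigma)$ be a torsion-free pencil over $\Lambda$. Suppose that there is no nonzero morphism $J^\top\to J$, and that $J^\top$ has no marking. Then, after adjoining one new pair of variables $t,t^*$, there is an admissible family containing $\Ss$ and a completion of $J$.
\end{lemma}

\begin{proof}
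By (P1), choose $Q\ne0$ with $P\cong N\oplus Q$, and choose generators $p$ of $P$ and $q$ of $Q$. The pencil
$$J^+=(P,\,N\oplus Q,\,\sigma+p\otimes t\otimes q)$$
is reduced and satisfies (A3). We show that adding the pencils isomorphic to $J^+$ or $(J^+)^\top$ to $\Ss$ preserves (A1) and (A2).

For (A1), let $X$ be either a member of $\Ss$ or $(J^+)^\top$. The variable $t$ does not occur in $X$. Up to transposition, there are three kinds of morphism $(f,g)$ to consider.
\begin{itemize}
\item $J^+\to X$. Comparing coefficients of $t$ gives $fp\otimes q=0$. So $f=0$, and the morphism is zero by Lemma~\ref{lem:image}(1).
\item $X\to J^+$. Comparing coefficients of $t$ gives $gq=0$, so $(f,g|_N)$ is a morphism $X\to J$. If $X\in\Ss$, it is zero because $J$ is torsion-free. If $X=(J^+)^\top$, comparing coefficients of $t^*$ also gives $fq=0$. Then $(f|_N,g|_N)$ is a morphism $J^\top\to J$, which is zero by hypothesis.
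\item $J^+\to J^+$. Here $fp\otimes q=p\otimes gq$, so $f$ is a scalar $c$. The morphism $(f-c,g-c)$ is zero by Lemma~\ref{lem:image}(1), so $(f,g)$ is a scalar.
\end{itemize}

For (A2), recall that $\theta+\theta^\top$ involves only the variable $h$ when $\theta$ is semidefinite. If $\beta$ is a marking of $J^+$, the coefficient of $t$ therefore gives $\beta p\otimes q=0$. So $\beta=0$, which is absurd. If $\beta$ is a marking of $(J^+)^\top$, the coefficient of $t^*$ gives $\beta q\otimes p=0$. Then $\beta|_N$ is a marking of $J^\top$, contrary to hypothesis. So the new members have no markings.
\end{proof}

\begin{proposition}\label{prop:saturated}
There is a saturated admissible family over some set $\Lambda$.
\end{proposition}

\begin{proof}
Let $\Ss$ be admissible over $\Lambda$, and fix $\Lambda_0\subseteq\Lambda$. Call a pencil over $\Lambda_0$ \emph{pending} if it is torsion-free and has no completion. A pencil that is not pending cannot become pending when $\Ss$ is enlarged. We claim that, if there are pending pencils, then $\Lambda$ and $\Ss$ can be enlarged so that one of them ceases to be pending.

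Let $\Oo$ be the class of pencils over $\Lambda_0$ that are orthogonal to $\Ss$. It is closed under transposition, and its members are pending by Remark~\ref{rem:orthogonal}.

Suppose first that $\Oo$ is empty, and let $J$ be pending. Then $J^\top$ is left reduced and has no nonzero morphism to a member of $\Ss$. By Lemma~\ref{lem:image}, the image of a nonzero morphism $J^\top\to J$ would belong to $\Oo$. By Lemma~\ref{lem:marking}, a marking of $J^\top$ would also produce a member of $\Oo$. So neither exists, and Lemma~\ref{lem:adjoin} provides a completion of $J$.

Suppose now that $\Oo$ is nonempty, and let $\Oo_{\min}$ consist of its members of least size. Lemmas~\ref{lem:image} and~\ref{lem:marking}, together with the inequality $|\beta\sigma|\le|\sigma|$, give the following.
\begin{enumerate}[\rm (i)]
\item If $(f,g)\colon(P,N,\sigma)\to(P',N',\sigma')$ is a nonzero morphism between members of $\Oo_{\min}$, then its image belongs to $\Oo_{\min}$. Hence $f\lambda(\sigma)=\lambda(\sigma')$ and $g\rho(\sigma')=\rho(\sigma)$.
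\item If $(P,N,\sigma)\in\Oo_{\min}$ has a marking, then $\Oo_{\min}$ contains a square pencil, and $|\beta\sigma|=|\sigma|$ for every marking $\beta$.
\end{enumerate}
We distinguish two cases.

\emph{Case 1: $\Oo_{\min}$ contains no square pencil.} Take $J=(P,N,\sigma)\in\Oo_{\min}$. By (ii), $J^\top$ has no marking. By (i), the image of a nonzero morphism $J^\top\to J$ would be a member $(P,P,\tau)$ of $\Oo_{\min}$ with $\lambda(\tau)=\rho(\tau)=\lambda(\sigma)$, and so would be square. Hence Lemma~\ref{lem:adjoin} provides a completion of $J$.

\emph{Case 2: $\Oo_{\min}$ contains a square pencil $X=(N,N,\sigma)$.} Put $W=\lambda(\sigma)=\rho(\sigma)$. By (i), a nonzero morphism $(f,g)$ from $X$ or $X^\top$ to $X$ or $X^\top$ satisfies $fW=gW=W$. It is therefore an isomorphism, by Lemma~\ref{lem:CH}. If $\beta$ is a marking of $X$, then (ii) gives $\rho(\beta\sigma)=W$. So $\beta W=\lambda(\beta\sigma)=W$ by Lemma~\ref{lem:semidefinite}(2), and $\beta$ is an isomorphism. The same applies to $X^\top$. Thus adding the pencils isomorphic to $X$ or $X^\top$ to $\Ss$ gives an admissible family, for which $X$ is no longer torsion-free.

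This proves the claim. The union of a chain of admissible families is admissible, and the isomorphism classes of pencils over $\Lambda_0$ form a set. By transfinite recursion, we can therefore enlarge $\Lambda$ and $\Ss$ so that no pencil over $\Lambda_0$ is pending.

Starting from Example~\ref{ex:H} and repeating this, we obtain increasing sequences of sets $\Lambda_n$ and of admissible families $\Ss_n$ over $\Lambda_n$, such that no pencil over $\Lambda_n$ is pending for $\Ss_{n+1}$. Each pencil involves only finitely many variables. Hence $\bigcup_n\Ss_n$ is saturated over $\bigcup_n\Lambda_n$.
\end{proof}

\emph{For the rest of the paper we fix a saturated admissible family $\Ss$ over a set $\Lambda$, and all pencils are over $\Lambda$.}

\section{The algebra associated to an admissible family}\label{sec:algebra}

We now turn pencils into elements of an algebra with involution, and invert the members of $\Ss$.

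\subsection{Definition of the algebra $R$}
Let $L^*=\{a^*:a\in L\}$ be a copy of the opposite algebra of $L$, so that $(ab)^*=b^*a^*$. Form the triangular algebra
$$A=\begin{pmatrix}L&L\otimes U\otimes L^*\\0&L^*\end{pmatrix}.$$
We write $e$ for the unit of $L$, so that $e+e^*=1$ in $A$, and we abbreviate $a\otimes u\otimes b^*$ to $aub^*$. The algebra $A$ has a $K$-linear involution that exchanges $a$ with $a^*$ and satisfies $(aub^*)^*=bu^*a^*$.

A left $A$-module $Z$ amounts to a left $L$-module $eZ$, a right $L$-module $e^*Z$ with $z\cdot b=b^*z$, and $K$-linear maps $u\colon e^*Z\to eZ$ depending linearly on $u\in U$. A pencil $X=(P,N,\sigma)$ with $\sigma=\sum_k p_k\otimes u_k\otimes n_k$ acts on $Z$ by
$$X_Z\colon\Hom_L(N,e^*Z)\to P\otimes_LeZ,\qquad X_Z(\phi)=\sum_k p_k\otimes u_k\phi(n_k).$$
For every morphism $(f,g)\colon X\to X'$ we have
\begin{equation}\label{eq:natural}
X'_Z(\phi g)=(f\otimes1)X_Z(\phi).
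\end{equation}

By (P1), every pencil is isomorphic to one of the form $X=(pL,qL,\sigma)$, with $p,q\in L$ idempotents. In that case $X_Z\colon q^*Z\to pZ$ is left multiplication by
$$[\sigma]=\sum_k p_ku_kn_k^*\in pAq^*,$$
and $[\sigma^\top]=[\sigma]^*$.

\begin{definition}
Let $B$ be the algebra obtained from $A$ by adjoining, for each $S=(pL,qL,\sigma)\in\Ss$, an element $y_S$ subject to the relations
$$y_S=q^*y_Sp,\qquad[\sigma]y_S=p,\qquad y_S[\sigma]=q^*.$$
Put $R=eBe$.
\end{definition}

Since $\Ss$ is closed under transposition, the involution extends to $B$ by $y_S^*=y_{S^\top}$. We write $h^{-1}$ for $y_H$. Then $hh^{-1}=e$, $h^{-1}h=e^*$ and $(h^{-1})^*=h^{-1}$. It follows that $B\cong M_2(R)$, and that
\begin{equation}\label{eq:involution}
x^\#=hx^*h^{-1}
\end{equation}
defines a $K$-linear involution on $R$.

For each pencil $X$, the map $X_B$ is a homomorphism of finitely generated projective right $B$-modules. It is bijective when $X\in\Ss$.

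\begin{proposition}\label{prop:embedding}
The natural map $L\to R$ is injective.
\end{proposition}

\begin{proof}
It suffices to find a left $A$-module $Z$ such that $eZ$ is a faithful $L$-module and $S_Z$ is bijective for all $S\in\Ss$, because the action of $A$ on such a module extends to $B$.

Let $\Ss'$ be a set of representatives of the isomorphism classes in $\Ss$. Suppose that $Z$ is a module for which all the maps $S_Z$ are injective. We construct a module $Z'\supseteq Z$ with the same property, such that the image of $S_{Z'}$ contains $P\otimes_LeZ$ for every $S=(P,N,\sigma)\in\Ss'$.

By (A1), $\End(S)$ is a division ring, and by \eqref{eq:natural} it acts on $\coker S_Z$. Choose pairs $(S_j,c_j)$, with $S_j=(P_j,N_j,\sigma_j)\in\Ss'$ and $c_j\in P_j\otimes_LeZ$, such that for each $S\in\Ss'$ the elements $c_j$ with $S_j=S$ represent an $\End(S)$-basis of $\coker S_Z$. Put $e^*Z'=e^*Z\oplus\bigoplus_jN_j$. Let $eZ'$ be the cokernel of the map of left $L$-modules
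$$\bigoplus_j\Hom_L(P_j,L)\to eZ\oplus\bigoplus_jL\otimes U\otimes N_j,\qquad(\psi_j)_j\mapsto\Big(-\sum_j\psi_jc_j,\ (\psi_j\sigma_j)_j\Big),$$
where $\psi_jc_j$ stands for $(\psi_j\otimes1)c_j$. Let $u\in U$ act on $e^*Z$ as before, and on $N_j$ by $n\mapsto1\otimes u\otimes n$. Since $S_j$ is reduced, $\psi_j\sigma_j=0$ forces $\psi_j=0$. So $Z$ embeds in $Z'$.

Fix $S=(P,N,\sigma)\in\Ss'$. Then $P\otimes_LeZ'$ is the quotient of
$$(P\otimes_LeZ)\oplus\bigoplus_jP\otimes U\otimes N_j$$
by the elements $\big(-\sum_jf_jc_j,(f_j\sigma_j)_j\big)$, where $f_j\in\Hom_L(P_j,P)$ and almost all $f_j$ are zero. A homomorphism $\phi=(\phi_0,(g_j)_j)\colon N\to e^*Z'$ is sent by $S_{Z'}$ to the class of $\big(S_Z\phi_0,(\sigma g_j^\top)_j\big)$.

If $S_j=S$, then the inclusion of $N_j$ is sent to $c_j$. The image of $S_{Z'}$ is stable under $\End(S)$ and contains the image of $S_Z$. So it contains $P\otimes_LeZ$.

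Suppose that $S_{Z'}\phi=0$. Then there are maps $f_j$ with $f_j\sigma_j=\sigma g_j^\top$ for all $j$ and $S_Z\phi_0=-\sum_jf_jc_j$. The first condition says that $(f_j,g_j)$ is a morphism $S_j\to S$. By (A1), it is zero unless $S_j=S$. The second condition is then an $\End(S)$-linear relation among basis elements of $\coker S_Z$. So all $(f_j,g_j)$ vanish. Hence $S_Z\phi_0=0$, and $\phi=0$.

Now start from the module with $eZ=L$ and $e^*Z=0$, and iterate the construction. The union of $Z\subseteq Z'\subseteq Z''\subseteq\cdots$ has the required properties.
\end{proof}

Applying the involution, we see that $L^*$ also embeds in $B$. Consequently, if $Q\neq0$, then both $Q\otimes_LeB$ and $\Hom_L(Q,e^*B)$ are nonzero.

\subsection{Describing elements by pencils}
Let $X=(P,N,\sigma)$ be a pencil with $X_B$ bijective. For $n\in N$ and $p\in P$, put
$$\langle n,X,p\rangle=\big(X_B^{-1}(p\otimes e)\big)(n)\in e^*Be.$$
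When $P$ and $N$ are right ideals of $L$, this element is $n^*[\sigma]^{-1}p$. It follows that $X^\top_B$ is bijective, and that
\begin{equation}\label{eq:adjoint}
\langle n,X,p\rangle^*=\langle p,X^\top,n\rangle.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $(y_{ij})$ be a finite matrix over $e^*Be$. Then there are a pencil $X=(P,N,\sigma)$ with $X_B$ bijective, and elements $n_i\in N$ and $p_j\in P$, such that $y_{ij}=\langle n_i,X,p_j\rangle$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of all elements $\langle n,X,p\rangle$. It contains every $y_S$, and it is closed under addition, as one sees by taking direct sums of pencils. Also $b^*\langle n,X,p\rangle a=\langle nb,X,pa\rangle$ for $a,b\in L$. For $u\in U$ we have
$$\langle n,X,p\rangle\,u\,\langle n',X',p'\rangle=\langle n,X'',p'\rangle,$$
where $X''=(P\oplus P',\,N\oplus N',\,\sigma+\sigma'-p\otimes u\otimes n')$. The map $X''_B$ is bijective because it is triangular.

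It follows that $h\Gamma+h\Gamma h+\Gamma+\Gamma h$ is a subalgebra of $B$ containing the image of $A$ and all the $y_S$. So it equals $B$, and $\Gamma=e^*Be$.

Finally, write $y_{ij}=\langle n_{ij},X_{ij},p_{ij}\rangle$, and take $X=\bigoplus_{i,j}X_{ij}$, $n_i=\sum_jn_{ij}$ and $p_j=\sum_ip_{ij}$.
\end{proof}

\begin{lemma}\label{lem:schur}
Let $a,b\in L$ be idempotents and let $x\in aBb^*$. There are pencils $X=(P,N,\sigma)$ and $X'=(P\oplus aL,N\oplus bL,\sigma')$ such that $X_B$ is bijective and $X'_B$ has the same kernel and cokernel, up to isomorphism, as $x\colon b^*B\to aB$.
\end{lemma}

\begin{proof}
Write $h^{-1}xh^{-1}=\langle n,X,p\rangle$, and put $\sigma'=\sigma+p\otimes h\otimes b-a\otimes h\otimes n$. For $\phi\in\Hom_L(N,e^*B)$ and $z\in b^*B$, we have
$$X'_B(\phi,z)=\big(X_B\phi+p\otimes hz,\ -ah\phi(n)\big).$$
The Schur complement of the invertible block $X_B$ is $z\mapsto ah\langle n,X,p\rangle hz=xz$.
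\end{proof}

\section{The monoid of $R$}\label{sec:monoid}

In this section we show that $R$ is regular and that the auxiliary variables have not changed the monoid.

We first make an observation. For $Q\ne0$, the pencil $(Q,0,0)$ is torsion-free. Its completion has the form $(Q,Q',\sigma')$, and $Q'\cong Q$ by (A3). Hence
\begin{equation}\label{eq:selfdual}
\Hom_L(Q,e^*B)\cong Q\otimes_LeB.
\end{equation}

We shall also use a quotient construction. Let $X=(P,N,\sigma)$ be right reduced, and let $(f,g)\colon S\to X$ be a nonzero morphism with $S=(P_S,N_S,\sigma_S)\in\Ss$. Let $\pi\colon P\to P/fP_S$ be the quotient map. Since $\pi\sigma g^\top=\pi f\sigma_S=0$, we obtain a pencil
\begin{equation}\label{eq:quotient}
\overline X=(P/fP_S,\ \ker g,\ \pi\sigma).
\end{equation}
By Lemma~\ref{lem:image}(1), $\pi$ kills a nonzero subspace of $\lambda(\sigma)$. So $|\pi\sigma|<|\sigma|$.

\begin{lemma}\label{lem:cokernel}
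For every pencil $X$ there is $Q$ with $\coker X_B\cong Q\otimes_LeB$. If $X$ is torsion-free, then $\coker X_B\ne0$.
\end{lemma}

\begin{proof}
Let $X=(P,N,\sigma)$. Suppose that $X$ is torsion-free, with completion $X^+=(P,N\oplus Q,\sigma+\sigma')$. The map $X^+_B$ is bijective, and its restriction to $\Hom_L(N,e^*B)$ is $X_B$. So $\coker X_B\cong\Hom_L(Q,e^*B)\ne0$, and \eqref{eq:selfdual} applies.

In general we argue by induction on $|\sigma|$. Replacing $N$ by its direct summand $\rho(\sigma)L$ does not change the image of $X_B$, so we may assume that $X$ is right reduced. If $P=0$ or $X$ is torsion-free, we are done. Otherwise there is a nonzero morphism $(f,g)\colon S\to X$ with $S\in\Ss$. Since $S_B$ is onto, \eqref{eq:natural} shows that the image of $X_B$ contains $fP_S\otimes_LeB$. Hence $\coker X_B\cong\coker\overline X_B$, and the induction hypothesis applies.
\end{proof}

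\begin{lemma}\label{lem:index}
If $X=(P,N,\sigma)$ and $X_B$ is bijective, then $[P]=[N]$ in $K_0(L)$.
\end{lemma}

\begin{proof}
We use induction on $|\sigma|$. The kernel of $X_B$ contains $\Hom_L(N/\rho(\sigma)L,e^*B)$, so $X$ is right reduced. In particular, if $P=0$ then $N=0$.

Suppose that $P\ne0$. By Lemma~\ref{lem:cokernel}, $X$ is not torsion-free. So there is a nonzero morphism $(f,g)\colon S\to X$ with $S=(P_S,N_S,\sigma_S)\in\Ss$. We claim that $f$ is injective and $g$ is surjective.

Let $\kappa\colon N_S\to N_S/gN$ be the quotient map. Since $f\sigma_S\kappa^\top=\sigma(\kappa g)^\top=0$, we have a right reduced pencil
$$J=(\ker f,\ N_S/gN,\ \sigma_S\kappa^\top)$$
and a morphism $(\mathrm{incl},\kappa)\colon J\to S$. Given $c\in\ker f\otimes_LeB$, write $c=S_B\phi$. By \eqref{eq:natural} we have $X_B(\phi g)=0$. So $\phi g=0$, and $\phi$ factors through $\kappa$. This shows that $J_B$ is onto. By Lemma~\ref{lem:cokernel}, $J$ is not torsion-free.

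If $\ker f\neq0$, there is therefore a nonzero morphism from a member of $\Ss$ to $J$. Its composite with $J\to S$ is nonzero, and so is an isomorphism by (A1). This forces $\ker f=P_S$, contrary to Lemma~\ref{lem:image}(1). Thus $\ker f=0$. Then $\sigma_S\kappa^\top=0$, and so $\kappa=0$ because $S$ is reduced. This proves the claim.

By the claim, the maps $S_B$, $X_B$ and $\overline X_B$ form a morphism of short exact sequences. The first two are bijective, hence so is the third. By induction, $[P]-[P_S]=[N]-[N_S]$. Finally, $[P_S]=[N_S]$ by (A3).
\end{proof}

\begin{theorem}\label{thm:monoid}
The algebra $R$ is regular, and the natural map $\V(L)\to\V(R)$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $x\in R$. Apply Lemma~\ref{lem:schur} to $xh\in eBe^*$, and then apply Lemma~\ref{lem:cokernel}. This gives
$$eB/xB\cong Q\otimes_LeB$$
for some $Q$. This module is projective, so $xB$ is a direct summand of $B$. Hence $x\in xBx=xRx$, and $R$ is regular.

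If $\epsilon\in R$ is an idempotent, taking $x=e-\epsilon$ gives $\epsilon B\cong Q\otimes_LeB$. So $\epsilon R\cong Q\otimes_LR$. The classes of principal right ideals generate $\V(R)$, and therefore $\V(L)\to\V(R)$ is onto.

For injectivity, by (P1) it suffices to consider idempotents $a,b\in L$ with $aR\cong bR$. If one of them is zero, then so is the other, by Proposition~\ref{prop:embedding}. Otherwise, \eqref{eq:selfdual} gives $b^*B\cong bB\cong aB$. So some $x\in aBb^*$ defines a bijection $b^*B\to aB$. For the pencils $X$ and $X'$ of Lemma~\ref{lem:schur}, both $X_B$ and $X'_B$ are then bijective. Lemma~\ref{lem:index} yields
$$[P]=[N]\qquad\text{and}\qquad[P]+[aL]=[N]+[bL]$$
in $K_0(L)$. Hence $aL\cong bL$, by (P2).
\end{proof}

\section{The involution of $R$}\label{sec:involution}

It remains to show that the involution \eqref{eq:involution} is proper. We first prove the statement about kernels that motivated Definition~\ref{def:semidefinite}.

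\begin{proposition}\label{prop:kernel}
Let $Y=(N,N,\theta)$ with $\theta$ semidefinite. If $\phi\in\Hom_L(N,e^*B)$ satisfies $Y_B\phi=0$, then $\phi$ vanishes on $D(\theta)$.
\end{proposition}

\begin{proof}
We use induction on $|\theta|$. If $\theta=0$, then $D(\theta)=0$. Otherwise, we replace $N$ by its direct summand $\lambda(\theta)L$, and so assume that $Y$ is reduced. By Remark~\ref{rem:orthogonal}, $Y$ has a nonzero morphism to or from a member of $\Ss$. Hence one of the two alternatives in Lemma~\ref{lem:cascade} holds.

Suppose that (a) holds, and let $(f,g)\colon Y\to S$ be nonzero, with $S=(P_S,N_S,\sigma_S)\in\Ss$. By \eqref{eq:natural} we have $S_B(\phi g)=0$, so $\phi g=0$. Thus $\phi=\bar\phi\kappa$, where $\kappa\colon N\to\bar N=N/gN_S$ is the quotient map. The tensor $\bar\theta=\kappa\theta\kappa^\top$ is semidefinite. By Lemma~\ref{lem:image}(1), $\kappa$ kills a nonzero subspace of $\rho(\theta)$, so $|\bar\theta|<|\theta|$. For $\bar Y=(\bar N,\bar N,\bar\theta)$ we have
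$$\bar Y_B\bar\phi=(\kappa\otimes1)Y_B\phi=0.$$
By induction, $\bar\phi$ vanishes on $D(\bar\theta)=\kappa D(\theta)$. So $\phi$ vanishes on $D(\theta)$.

Suppose that (b) holds, and put $Y_i=(N_i,N_i,\theta_i)$ for $i=1,2$. The $N_2$-component of the equation $Y_B\phi=0$ reads $(Y_2)_B(\phi|_{N_2})=0$. By induction, $\phi$ vanishes on $D(\theta_2)=\pi_2D(\theta)$. Hence $\theta_{12}$ contributes nothing to $Y_B\phi$, and the $N_1$-component of the equation reads $(Y_1)_B(\phi|_{N_1})=0$. Since $Y_1\in\Ss$, we get $\phi|_{N_1}=0$. So $\phi$ vanishes on $N_1+\pi_2D(\theta)$, which contains $D(\theta)$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $K$ be a field and let $L$ be a purely infinite simple regular $K$-algebra. Then $L$ embeds in a $K$-algebra $R$ with a $K$-linear involution $\#$ such that:
\begin{enumerate}[\rm (1)]
\item $R$ is regular and purely infinite simple;
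\item the induced map $\V(L)\to\V(R)$ is an isomorphism;
\item if $(a_1,\dots,a_d)$ is anisotropic over $K$ and $\sum_ia_ix_i^\#x_i=0$ in $R$, then all $x_i$ are zero.
\end{enumerate}
In particular $R$ is $*$-regular, and its involution is positive definite if $K$ is formally real.
\end{theorem}

\begin{proof}
Take the algebra $R$ of Section~\ref{sec:algebra}, with the involution \eqref{eq:involution}. By Proposition~\ref{prop:embedding} and Theorem~\ref{thm:monoid}, it contains $L$, is regular, and satisfies (2). By (2) and (P1), every nonzero principal right ideal of $R$ has a direct summand isomorphic to $R\oplus R$. This gives (1).

For (3), replacing $x_i$ by $x_i^\#$, we may suppose that $\sum_ia_ix_ix_i^\#=0$. Let $z$ be the column with entries $z_i=x_i^*\in e^*Be^*$, and let $\mathbf h=\operatorname{diag}(a_1h,\dots,a_dh)$. Our assumption says that
$$z^*\mathbf hz=0,$$
where $*$ now denotes the conjugate transpose. We must show that $z=0$.

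The ring $B\cong M_2(R)$ is regular, so there is a row $w$ over $e^*Be$ with $\mathbf hzw\mathbf hz=\mathbf hz$. Put $y=zw$, a $d\times d$ matrix over $e^*Be$. The $a_i$ are nonzero, so we can cancel $\mathbf h$ on the left. We obtain
\begin{equation}\label{eq:y}
y\mathbf hz=z,\qquad y^*\mathbf hz=w^*z^*\mathbf hz=0.
\end{equation}

By Lemma~\ref{lem:linear}, write $y_{ij}=\langle n_i,X,p_j\rangle$ with $X=(P,N,\sigma)$. Define $\phi_1\colon N\to e^*B$ and $\phi_2\colon P\to e^*B$ by
$$X_B\phi_1=\sum_ja_j\,p_j\otimes hz_j,\qquad X^\top_B\phi_2=\sum_ja_j\,n_j\otimes hz_j.$$
By \eqref{eq:adjoint} and \eqref{eq:y},
$$\phi_1(n_i)=\sum_ja_jy_{ij}hz_j=z_i,\qquad\phi_2(p_i)=\sum_ja_jy_{ji}^*hz_j=0.$$

Now let $M=N\oplus P$, let $\phi=(\phi_1,\phi_2)\colon M\to e^*B$, and put $m_i=n_i-p_i\in M$. Then $\phi(m_i)=z_i$. The tensor
$$\theta=\sigma-\sigma^\top+\sum_ia_i\,m_i\otimes h\otimes m_i\ \in\ M\otimes U\otimes M$$
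is semidefinite, and for $Y=(M,M,\theta)$ we have
$$Y_B\phi=X_B\phi_1-X_B^\top\phi_2+\sum_ia_i(n_i-p_i)\otimes hz_i=0.$$
Each $m_i$ lies in $D(\theta)$, so Proposition~\ref{prop:kernel} gives $z_i=\phi(m_i)=0$. This proves (3).

The last assertion follows by taking the tuples $(1)$ and $(1,\dots,1)$.
\end{proof}

We finish with some consequences. The first one answers Handelman's question.

\begin{corollary}\label{cor:embedding}
Every algebra over a field $K$ embeds in a simple $*$-regular $K$-algebra $R$ in which all nonzero finitely generated projective modules are isomorphic. The involution can be taken positive definite if $K$ is formally real.

In particular, over every field there is a $*$-regular algebra $R$ with $R_R\cong R_R\oplus R_R$. Such an algebra is neither directly finite nor unit-regular.
\end{corollary}

\begin{proof}
Let $F$ be a $K$-algebra, and choose an infinite cardinal $\mu\ge\dim_KF$. Let $W$ be the direct sum of $\mu$ copies of the left module $F$. Let $L$ be the quotient of $\End_K(W)$ by the ideal of operators of rank less than $\mu$.

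The algebra $L$ is regular, satisfies $L_L\cong L_L\oplus L_L$, and has every nonzero principal right ideal isomorphic to $L$. So it is purely infinite simple, and $\V(L)=\{0,[L]\}$. Every nonzero element of $F$ acts on $W$ with rank $\mu$, so $F$ embeds in $L$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:K0}
Let $K$ be a field and let $G$ be a countable abelian group. There is a purely infinite simple $*$-regular $K$-algebra $R$ with $K_0(R)\cong G$, and hence with $\V(R)\cong G\sqcup\{0\}$.
\end{corollary}

\begin{proof}
By \cite[Theorem 8.4]{AGP}, there is a purely infinite simple regular $K$-algebra $L$ with $K_0(L)\cong G$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
The lattice of all subspaces of any vector space over a division ring embeds, as a lattice with $0$ and $1$, in a modular ortholattice.
\end{corollary}

\begin{proof}
The subspace lattice is isomorphic to the lattice of principal right ideals of the endomorphism ring $F$, which is a regular algebra over a prime field. By Corollary~\ref{cor:embedding}, $F$ embeds in a $*$-regular ring $R$. The principal right ideals of $R$ form a modular ortholattice \cite{Kap}.

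The map $I\mapsto IR$ preserves $0$, $1$ and sums. It preserves intersections because $R$ is flat over the regular ring $F$. It is injective because $\epsilon R\cap F=\epsilon F$ for every idempotent $\epsilon\in F$.
\end{proof}

\begin{remark}
Corollary~\ref{cor:embedding} applies in particular to the algebras of adaptable separated graphs from \cite{ABPS}. As explained in the Introduction, the embedding cannot in general respect their natural involution. Corollary~\ref{cor:K0} realizes, by $*$-regular algebras, the monoids of those adaptable separated graphs that consist of a single regular component. We do not know whether the monoid of every adaptable separated graph can be realized in this way. Pure infiniteness was used in Lemma~\ref{lem:adjoin} to find the complement $Q$, and a different argument would be needed in the presence of free primes.
\end{remark}

\end{document}
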